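\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\bv}{\mathbf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sT}{\mathsf T}
\newcommand{\sm}{\mathsf m}
\newcommand{\cut}{\mathsf c}
\newcommand{\sw}{\mathsf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lx}{\lessapprox}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Nonlinear Landau damping in the whole space\\ and the survival of Langmuir waves}
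\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping for the unscreened Vlasov--Poisson system on $\RR^3_x\times\RR^3_v$ near every smooth homogeneous equilibrium that satisfies Penrose's criterion and has sufficiently thin and regular tails. The equilibrium need not be radial or analytic, and it may have compact support. Small, smooth, localized and neutral perturbations scatter to free transport, and the electric field decays at the linear rate $t^{-3/2}$ up to an arbitrarily small loss. In $L^2$, the field converges to a free Langmuir wave whose wave numbers lie below the survival threshold. This threshold therefore governs the nonlinear dynamics as well. The electric energy tends to zero near positive equilibria, and it has in general a positive limit near compactly supported ones.
\end{abstract}

\tableofcontents

\section{Introduction}

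A hot plasma is essentially collisionless, and yet a small disturbance of a stable equilibrium is expected to die out \cite{Landau}. We study this question for electrons that fill the whole space over a uniform ion background and interact by the Coulomb force:
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad f_{|t=0}=\mu(v)+f_0(x,v),\\
&E=-\nabla_x\phi,\qquad -\Delta_x\phi=\rho=\int_{\RR^3}(f-\mu)\,dv .
\end{aligned}\right.
\end{equation}
On the torus, Mouhot and Villani \cite{MV} proved nonlinear damping near all analytic equilibria whose dielectric function is bounded away from zero. In $\RR^3$ no nontrivial equilibrium has this property, since long Langmuir waves are damped very weakly or not at all. Our aim is a nonlinear theorem for general equilibria in the presence of these waves.

\subsection{Survival threshold}

Write $\xi=(\tau,k)$ and $\bv=(1,v)$. The modes $e^{i(\tau t+k\cdot x)}$ of the linearized system are the zeros of the dielectric function
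\begin{equation}\label{defD}
D(\xi)=1-F(\xi),\qquad F(\xi)=\int_{\RR^3}\frac{\mu(v)\,dv}{(\xi\cdot\bv-i0)^2}.
\end{equation}
A wave is faster than all particles of the equilibrium when $\xi$ or $-\xi$ lies in the cone
$$\cU=\{\xi\in\RR^4:\ \xi\cdot\bv\ge0\text{ for all }v\in\operatorname{supp}\mu\}.$$
On this cone $F$ is real and decreasing in $\tau$. The zero set $\Sigma_0$ of $D$ in $\cU$ is therefore the graph of a function $\tau_*(k)$ over the \emph{survival set}
$$\cS=\{r\omega:\ |\omega|=1,\ 0\le r\le\kappa_0(\omega)\},\qquad \kappa_0(\omega)^2=\int\frac{\mu(v)\,dv}{(\Upsilon(\omega)+\omega\cdot v)^2},$$
where $\Upsilon(\omega)=-\inf_{\operatorname{supp}\mu}\omega\cdot v$. For radial $\mu$, the number $\kappa_0$ is the survival threshold introduced by Nguyen \cite{N1}. If $\mu$ is positive everywhere, then $\cS=\{0\}$. If $\mu$ has compact support, then $\cS$ is a neighborhood of the origin, and an open set of linear waves is not damped at all.

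\subsection{Equilibria}\label{sec-mu}

For a unit vector $\omega$, set
$$\mu_\omega(u)=\int_{v\cdot\omega=u}\mu,\qquad \fm_\omega(u)=\sup_{v\cdot\omega\ge u}\mu(v).$$
Let $N_0$ be a large integer. We consider equilibria $\mu\ge0$, $\mu\not\equiv0$, with the following properties.
\begin{itemize}
\item[(H1)] \emph{Regularity.} $\mu\lesssim\la v\ra^{-N_0}$, and $|\partial^\alpha\mu|\lesssim\mu^{1-1/N_0}$ for $|\alpha|\le N_0$.
\item[(H2)] \emph{Decreasing tails.} There is $m_0>0$ such that $-\mu_\omega'(u)\ge m_0\,\fm_\omega(u)^{1+1/N_0}$ whenever $\fm_\omega(u)\le m_0$.
\item[(H3)] \emph{Penrose's criterion} \cite{Penrose}. If $\mu_\omega'(u)=0$ and $\mu$ has mass on both sides of the plane $v\cdot\omega=u$, then
$$\int\frac{\mu_\omega'(u')}{u'-u}\,du'<0 .$$
\end{itemize}

For radial $\mu$ one has $\mu_\omega'(u)=-2\pi u\,\mu(u\omega)$. Hence (H2) and (H3) hold for every radial profile that is positive on a ball $\{|v|<\Upsilon\}$, $\Upsilon\le\infty$, vanishes outside it, and decreases near its boundary. Examples that also satisfy (H1) are the Maxwellian, the bump function $\exp(-1/(1-|v|^2)_+)$, and, for large $n$, the profiles $(1-|v|^2)_+^n$ and $\la v\ra^{-n}$. The hypotheses are invariant under invertible affine maps of $v$, so drifting and anisotropic versions of these examples are included.

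\subsection{Main results}

\begin{theorem}\label{main}
For every $\delta_0>0$ there is $N_0$ with the following property. Let $\mu$ satisfy {\rm(H1)--(H3)}. Then there is $\epsilon_0>0$ such that, whenever
\begin{equation}\label{data}
\iint f_0\,dxdv=0,\qquad \sum_{|\alpha|\le N_0}\big\|\la x,v\ra^{N_0}\partial_{x,v}^\alpha f_0\big\|_{L^\infty}\le\epsilon\le\epsilon_0,
\end{equation}
the system \eqref{VP} has a global classical solution with $\|E(t)\|_{L^2}\lesssim\epsilon$ and
\begin{equation}\label{decay}
\|E(t)\|_{L^\infty}+\|\rho(t)\|_{L^\infty}\lesssim\epsilon\la t\ra^{-3/2+\delta_0}.
\end{equation}
Moreover, there are a final state $f_\infty$ and an absolute constant $c>0$ such that
\begin{equation}\label{scatter}
\|f(t,x+tv,v)-f_\infty(x,v)\|_{L^\infty_{x,v}}\lesssim\epsilon\la t\ra^{-c}.
\end{equation}
\end{theorem}

The solution is unique among those for which $\|E\|_{L^2\cap W^{1,\infty}}$ and $\|\la v\ra^5(f-\mu)\|_{L^2}$ are locally bounded in time. Our second result identifies the part of the field that survives.

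\begin{theorem}\label{survival}
For the solution of Theorem \ref{main}, there is $\cA\in L^2(\cS)$ such that
$$\lim_{t\to\infty}\Big\|E(t)-\frac{2}{(2\pi)^3}\Re\int_{\cS}e^{i(\tau_*(k)t+k\cdot x)}\cA(k)\,dk\Big\|_{L^2}=0 .$$
In particular, $\|E(t)\|_{L^2}^2\to2(2\pi)^{-3}\|\cA\|_{L^2}^2$. As $\epsilon\to0$,
\begin{equation}\label{amplitude}
\cA(k)=\frac{-ik}{|k|^2\,\partial_\tau D(\tau_*(k),k)}\iint\frac{e^{-ik\cdot x}f_0(x,v)}{\tau_*(k)+k\cdot v-i0}\,dxdv+o(\epsilon)\quad\text{in }L^2(\cS).
\end{equation}
\end{theorem}

Thus the whole electric energy is absorbed near a positive equilibrium. Near a compactly supported one, an energy of order $\epsilon^2$ stays in the field forever, unless the explicit term in \eqref{amplitude} is $o(\epsilon)$. The integer $N_0$ produced by the proof is very large, so equilibria that vanish at a low order at the edge of their support are not covered.

\subsection{Resonant particles}

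A Langmuir wave has the form $t^{-3/2}e^{i\theta(t,x)}$, with $\theta$ homogeneous of degree one. A particle whose path is tangent to a level set of $\theta$ at time $t$ receives an impulse of order $1/t$. By time $2t$, this displaces it by a distance that does not decay with $t$. The waves still present at time $t$ resonate with a fraction about $1/t$ of the particles, which is just enough to alter these waves between times $t$ and $2t$. The interaction is therefore critical. We handle it with three ideas.

First, although the phase $\theta$ comes from no symmetry, every vector field tangent to its level sets can be lifted to the particle trajectories. The lift moves both the endpoint of the trajectory and its point of tangency along the field. This shows that the nonlinear current inherits the oscillatory structure of the electric field (Proposition \ref{regular}).

Second, a resonant particle is pushed in one direction only. In three dimensions, very few particles are pushed in the direction needed to produce an echo of a given wave. This makes the linearized interaction subcritical (Lemma \ref{echo}).

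Third, the first estimate loses powers of $t$ and the second carries no regularity, but the two can be interpolated. We obtain slightly more than $3/2$ vector fields in $L^2$, which is what the impulse bound requires.

\subsection{Related works}

The slow linear damping in the whole space was observed by Glassey and Schaeffer \cite{GS}. The linearized field was decomposed into waves and a faster remainder in \cite{BMM2,HNR2}; see also \cite{IPWW2}. Our starting point is \cite{N1}, which treats radial equilibria with or without compact support, finds the survival threshold, and proves the convexity of the dispersion relation below it. Further linear estimates for compactly supported equilibria are in \cite{LNX}.

Nonlinear damping in $\RR^3$ is known for screened interactions \cite{BMM1,HNR1}. Without screening, it was proved near the Poisson equilibrium $\la v\ra^{-4}$ by Ionescu, Pausader, Wang and Widmayer \cite{IPWW1}; see \cite{NWZ} for another proof and \cite{IN} for two dimensions. The Maxwellian is treated in the recent work \cite{Max}, and we claim no novelty for that case. For all these equilibria the survival threshold is zero. Undamped waves are treated in \cite{N2} for the relativistic Vlasov--Klein--Gordon system, where every wave is faster than light and so resonates with no particle. We know of no earlier asymptotic stability result for \eqref{VP} near a compactly supported or an anisotropic equilibrium.

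Several of our tools are classical. The Lagrangian approach goes back to \cite{BD} and was used near equilibria in \cite{HNR1}. Our vector fields are modeled on Klainerman's boosts \cite{K}. Lemma \ref{averaging} is a form of velocity averaging \cite{GLPS}. The observation that echoes in $\RR^3$ need collinear wave vectors is due to Bedrossian, Masmoudi and Mouhot \cite{BMM1}. The iteration is a version of Tartar's nonlinear interpolation \cite{Tartar}.

\subsection{Notation}

We write $p=(t,x)$, $\sT=\partial_t+v\cdot\nabla_x$, and $\wh u(\xi)=\int e^{-i\xi\cdot p}u\,dp$. A \emph{line} is a curve $p_s=(s,x_0+sv)$. Scales are powers of two. The \emph{annulus $R$} is the set $\{\la p\ra\sim R\}$, and $\chi_R$ is a smooth partition of unity subordinate to the annuli. The Littlewood--Paley projections in $x$ are $P_\lambda$ and $P_{\le\lambda}$, with $P_1=P_{\le1}$. The $BV$ norm includes the supremum. Set
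$$a=\tfrac1{100},\qquad b=\tfrac a4,\qquad \beta=\tfrac32+b .$$
An absolute constant $0<b'\ll b$ is fixed in Proposition \ref{lipschitz}. We then take $\delta$ small, with $N_1=\delta^{-1/3}$ and $N=\delta^{-2}$ integers. Next we take $N_0$ large, and finally $\epsilon$ small. ``Smooth'' means having as many derivatives as the argument uses, which is the case for large $N_0$. We put
$$\sigma=\tfrac12-\delta,\qquad\|u\|_-=\|u\|_{\dot H^{-\sigma}(\RR^4)}.$$

Small losses are measured by a parameter $\Lambda\ge2$, which is at least the $\delta$-th power of the space-time scales under consideration. We write $A\lx B$ for $A\lesssim\Lambda^CB$. \emph{Exponents denoted by $C$ never depend on $\delta$, $N$ or $N_0$}, while implicit constants may. A quantity is \emph{negligible} if it is $O(\Lambda^{-N/10})$ times a fixed power of the scales, relative to the size of the functions involved. Such errors come from nonstationary phase and from tails of smooth cutoffs, and we discard them.

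\section{Laplace--Fourier approach}

\subsection{The dielectric function}

The function $-F$ is the Fourier transform of $\mathbf 1_{t>0}t^{-2}\mu(x/t)$, which is homogeneous and smooth away from the origin. Hence $F$ is homogeneous of degree $-2$, smooth on $\{\Im\tau\le0\}\setminus\{0\}$, and holomorphic in $\Im\tau<0$. For real $\xi$ we have $F(-\xi)=\overline{F(\xi)}$. If $k=-|k|\omega$, then
\begin{equation}\label{marginal}
F=|k|^{-2}H\Big(\frac{\tau}{|k|}\Big),\quad H(z)=\int\frac{\mu_\omega'(u)\,du}{u-z},\quad \Im H(u-i0)=-\pi\mu_\omega'(u).
\end{equation}
Put $\fm(\xi)=\sup\{\mu(v):\xi\cdot\bv\le0\}=\fm_\omega(\tau/|k|)$. For $\xi\ne0$, this function vanishes exactly on $\cU$ and is small near $\cU$.

\begin{lemma}\label{lemD}
\begin{itemize}
\item[(a)] On a convex conic neighborhood of $\cU\setminus\{0\}$, we have $\Re F>0$, $\partial_\tau\Re F<0$ and $\nabla^2\Re F>0$. There we set $\nu=(\Re F)^{-1/2}$ and $\Sigma=\{\nu=1\}\supset\Sigma_0$.
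\item[(b)] For $\Im\tau\le0$, outside any neighborhood of $\pm\Sigma_0$, we have $|D|\gtrsim1+|\xi|^{-2}$.
\item[(c)] For real $\xi$ near $\Sigma_0$ and small $\varepsilon\ge0$,
$$|D|\gtrsim|\nu-1|+\fm^{1+1/N_0},\qquad |D(\tau-i\varepsilon,k)|\gtrsim|D|+\varepsilon .$$
The derivatives of $D$ along the level sets of $\nu$, up to order $4N$, are $O(|D|^{1-N^{-3}})$.
\end{itemize}
\end{lemma}

\begin{proof}
By (H1), $\mu^{1/N_0}$ is Lipschitz. On $\cU$ we may therefore differentiate \eqref{defD} under the integral sign:
$$\nabla F=-2\int\frac{\mu\,\bv\,dv}{(\xi\cdot\bv)^3},\qquad\nabla^2F=6\int\frac{\mu\,\bv\otimes\bv\,dv}{(\xi\cdot\bv)^4}.$$
Since $\cU$ is a closed convex cone that contains no line, (a) follows by continuity.

By (H3), $H(u-i0)\notin[0,\infty)$ in the interior of the convex hull of $\operatorname{supp}\mu_\omega$, while $H>0$ on the rest of the real line. By (H2) and \eqref{marginal}, the argument of $H$ is then a continuous function on $\RR$ with values in $[0,2\pi]$, which tends to $0$ at $+\infty$ and to $2\pi$ at $-\infty$. At infinity $H\sim z^{-2}\int\mu$. The argument principle shows that $H$ has no zero in $\Im z<0$, and the maximum principle gives $0<\arg H<2\pi$ there. For $k=0$ we have $F=\tau^{-2}\int\mu$. So $F\in[0,\infty)$ only on $\pm\cU$, where $F>0$. Homogeneity and compactness give (b).

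Near $\Sigma_0$ we have $\Re D=1-\nu^{-2}$ and, by (H2), $-\Im D\gtrsim\fm^{1+1/N_0}$. Also $\partial_\tau D$ is close to a positive number, so replacing $\tau$ by $\tau-i\varepsilon$ decreases $\Im D$ by an amount comparable to $\varepsilon$. This gives the two lower bounds. Finally, a derivative of $\Im F$ is an integral over the plane $\xi\cdot\bv=0$ of derivatives of $\mu$ against powers of $v$ and of $|k|^{-1}\lesssim\la v\ra$. By (H1) it is $O(\fm^{1-\delta'})$, where $\delta'\to0$ as $N_0\to\infty$.
\end{proof}

We set $\fd=\min(1,|D|)$. This is a Lipschitz function on $\RR^4$.

\subsection{Resolvent equation}

Let $E$ be a field that vanishes for $t<0$. Let $(x^-,v^-)$ be the position at time $0$ of the characteristic $\dot X=V$, $\dot V=E(s,X)$ through $(t,x,v)$. Put $f^{in}=\mu+f_0$ and $f=f^{in}(x^-,v^-)$. The nonlinear part of the charge and current is
$$\cN[E]=\int\bv\Big(f-f^{in}(x-tv,v)+\int_{-\infty}^tE(s,x-(t-s)v)\cdot\nabla\mu(v)\,ds\Big)dv .$$
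It vanishes for $t\le0$ and has zero space-time divergence. By neutrality, $\int f_0\,dv=\nabla\cdot\Pi_0$ for a smooth and rapidly decaying $\Pi_0$. Therefore
$$J^0=\mathbf 1_{t>0}\int\bv f_0(x-tv,v)\,dv-\delta_{t=0}\,(0,\Pi_0)$$
has zero divergence too. For any four-vector $J=(J_t,J_x)$, define
\begin{equation}\label{defE}
\wh{\cE J}=-\frac{ik}{|k|}\,\frac{\wh J_t-i|k|^{-1}k\cdot\wh J_x}{(|k|+i\tau)D(\xi)},
\end{equation}
as a boundary value from $\Im\tau<0$. By Lemma \ref{lemD}, $\cE$ is \emph{causal}: it preserves the property of vanishing for $t<0$. If $J$ has zero divergence, then \eqref{defE} reduces to $-ik|k|^{-2}\wh J_t/D$. The density of the linear response to a gradient field $E$ has transform $F\,\wh{\nabla\cdot E}$. Hence $f$ solves \eqref{VP} for $t>0$ as soon as
\begin{equation}\label{fixed}
E=\cE(J^0+J),\qquad J=\cN[E].
\end{equation}

\subsection{Vector fields}

The phase of the Langmuir waves is the concave function $\theta(p)=\inf_{\xi\in\Sigma}\xi\cdot p$. By Lemma \ref{lemD}(a), it is smooth on the open cone $\cC\subset\{t>0\}$ generated by $\nabla\nu(\Sigma)$. There $d\theta(p)$ is the point of $\Sigma$ with normal $p$, and the kernel of $\nabla^2\theta(p)$ is $\RR p$.

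\begin{lemma}\label{tangency}
Let $\cC'$ be a closed subcone of $\cC$. Suppose that a line passes through $p\in\cC'$ and that $\varrho=|d\theta(p)\cdot\bv|$ is small. Then $|p|\lesssim|x_0|$, and $\theta$ has a critical point on the line at distance $O(\varrho|p|)$ from $p$. Between the two points, $-\partial_s^2\theta(p_s)\gtrsim|\bv|^2/|p|$. A line has at most one critical point in $\cC$.
\end{lemma}

\begin{proof}
We have $|p|\lesssim\theta(p)=d\theta\cdot(0,x_0)+s\,d\theta\cdot\bv$, which gives the first claim. Since $d\theta\cdot p\gtrsim|p|$ while $d\theta\cdot\bv$ is small, $\bv$ makes an angle $\gtrsim1$ with $\RR p$. This gives the bound on $\partial_s^2\theta$ and the critical point. Uniqueness follows from concavity.
\end{proof}

Fix a smooth even function $0\le\zeta(p)\le1$, homogeneous of degree zero, that vanishes near $\nabla\nu(\Sigma_0)$ and equals $1$ outside $\pm\cC_1$, for some closed subcone $\cC_1$ of $\cC$. Put $\zeta^*=\zeta\circ\nabla\nu$, extended by $1$. We extend $\theta$, $\nu$ and $\zeta^*$ as even functions. The letters $Z$ and $Z^*$ denote any of the fields
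\begin{align*}
Z:&\quad\zeta|p|\partial_{p_i},\qquad(1-\zeta)|p|(\partial_i\theta\,\partial_{p_j}-\partial_j\theta\,\partial_{p_i}),\\
Z^*:&\quad\zeta^*|\xi|\partial_{\xi_i},\qquad(1-\zeta^*)|\xi|(\partial_i\nu\,\partial_{\xi_j}-\partial_j\nu\,\partial_{\xi_i}),
\end{align*}
and $Z^\alpha$, $Z^{*\alpha}$ denote words of length $|\alpha|$. In pointwise estimates, $Z$ is cut off to $|p|\ge1/2$.

\begin{lemma}\label{duality}
$Z^{*\alpha}\wh u$ is a rapidly convergent sum of terms $c'(\xi)\,\wh{cZ^\gamma u}$, and $Z^\alpha u$ is a rapidly convergent sum of terms $c(p)\,(c'Z^{*\gamma}\wh u)^\vee$. Here $|\gamma|\le|\alpha|$, and $c,c'$ are smooth and homogeneous of degree zero.
\end{lemma}

\begin{proof}
The functions $Z(p\cdot\xi)$ and the functions $Z^*(p\cdot\xi)$ generate the same ideal of smooth functions on $S^3\times S^3$. Indeed, both families vanish exactly on the part of the submanifold $\{\xi\parallel d\theta(p)\}=\{p\parallel\nabla\nu(\xi)\}$ where $\zeta=0$. Near that set, both ideals are generated by $\zeta$ and the functions that vanish on the submanifold. So $Z^*e^{-ip\cdot\xi}=\sum c(p,\xi)Ze^{-ip\cdot\xi}$ and conversely, with $c$ homogeneous of degree zero in each variable. Integrate by parts, iterate, and expand the coefficients in spherical harmonics.
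\end{proof}

\section{Green function}

\subsection{Sources and multipliers}

Let
$$w_T(\xi)=T^{1/2}(1+T\fd)^{-a}\min(1,|\xi|+T^{-1})^{1/2}.$$
This weight varies slowly at scale $1/T$. Hence multiplication by smooth cutoffs at scale $T$ is bounded for the norm $\|w_T\wh J\|_{L^2}$.

For $1\le\ell\le T$, a \emph{$(T,\ell)$-atom} is a real four-vector $J$, supported in $t\ge0$, such that
\begin{equation}\label{atom}
\big\|\la\xi\ra^{-\frac12-\delta}\,w_T\,Z^{*\alpha}\big(p^\gamma\partial_x^{\gamma'}J\big)^\wedge\big\|_{L^2}\le\ell^{|\alpha|}T^{|\gamma|}
\end{equation}
for $|\alpha|\le N$, $|\gamma|\le2N$, $|\gamma'|\le6$. If $\ell=T$, we require this only for $\alpha=0$ and call $J$ a \emph{rough} atom. The sources that we consider have the form
\begin{equation}\label{source}
J=\epsilon\sum_{\ell\le T}T^{-b'}\ell^{-\beta}J_{T,\ell},\qquad J_{T,\ell}\text{ a $(T,\ell)$-atom}.
\end{equation}
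Up to a constant factor, $J^0$ has this form. Its part in $t\ge1$ is a symbol of order $-3$ in $p$, and gives $(T,1)$-atoms by Lemma \ref{duality}. Its part in $t\le2$ decays rapidly in $x$ and gives rough atoms. The factor $\la\xi\ra^{-1/2-\delta}$ in \eqref{atom} is needed only for the Dirac mass in $J^0$.

A \emph{multiplier of cost $M$} is a symbol with $|\partial_k^\alpha\partial_\tau^j\sm|\lesssim(M/|k|)^{|\alpha|}(M/|\xi|)^j$. Fix an even cutoff $\chi^{osc}(\xi)$, equal to $1$ near $\pm\Sigma_0$ and supported where $\zeta^*=0$ and Lemma \ref{lemD}(c) applies. It splits any function into an \emph{oscillatory part} $u^{osc}$ and a \emph{regular part} $u^r$. On the frequency support of the latter, $\fd\gtrsim1$.

In the oscillatory part of $\cE J$, we may replace $\tau$ by $\tau-i\varepsilon$ in \eqref{defE}, with $\varepsilon=\Lambda^{-N^3}$. Indeed, the shift multiplies the kernel of $\cE$ by $e^{-\varepsilon t}$ and changes the regular part by $O(\varepsilon)$, and $\cE$ has norm $O(\la t\ra)$ on $L^2([0,t]\times\RR^3)$ by Lemma \ref{lemD}. So the error, with all the derivatives we use, is negligible on the annuli under consideration. We make this replacement in the estimates without further comment. By Lemma \ref{lemD},
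\begin{equation}\label{symbol}
|\cE(\xi)|\lesssim\frac{|\xi|}{\la\xi\ra^2(\fd+\varepsilon)} ,
\end{equation}
and each $Z^*$ costs $\Lambda$ on the factor $1/D$, and $|\xi|/|k|$ on the other factors.

\subsection{Impulse estimates}

The \emph{impulse} of $u$ along a segment of a line is $|\int u(p_s)\,ds|$. We write $\cI_R(u)$ for its supremum over the segments with a given velocity $v$ that lie in the annulus $R$. For functions on a three-dimensional surface, put $\|g\|_B=\|g\|_{L^2}^{1/4}\|g\|_{H^2}^{3/4}$.

\begin{lemma}\label{extension}
Let $g$ be supported in a small patch of $\pm\Sigma$ or of $S^3$, and let $u(p)=\int e^{ip\cdot\varsigma}g(\varsigma)\,d\varsigma$. On $\{|p|\sim R\}$ we have $|u|\lesssim R^{-3/2}\|g\|_B$, and the impulses of $u$ are $\lesssim(R\la v\ra)^{-1}\|g\|_B$.
\end{lemma}

\begin{proof}
Parametrize the segment by arclength. First let $g=\varphi$ be a fixed bump function. By stationary phase, $u$ is a sum of terms $|p|^{-3/2}c(p/|p|)e^{i\Phi(p)}$ and an error $O(|p|^{-5/2})$, where $\Phi$ is $\pm\theta$ or $\pm|p|$. Along the segment $\Phi'$ is monotone, and $|\Phi'|+R|\Phi''|\gtrsim1$ as in Lemma \ref{tangency}. Van der Corput's lemma bounds the impulse by $R^{-3/2}R^{1/2}$.

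In general, write the patch as a graph over a variable $k'\in\RR^3$, and $g=\varphi\int e^{-ik'\cdot y}\check g(y)\,dy$. The part $|y|\le R/10$ is a superposition of translates of the previous case, and $\|\check g\|_{L^1}\lesssim\|g\|_B$. The remaining part $g_1$ satisfies $\|g_1\|_{L^2}\lesssim R^{-3/2}\|g\|_B$. Its extension is bounded by $\|g_1\|_{L^2}$ both pointwise and in $L^2$ of any line. The latter follows from $TT^*$, because $\la p\ra^{-3/2}$ is integrable on lines. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}\label{linear}
Let $J$ be a $(T_1,\ell)$-atom, let $\sm$ have cost $\lx1$, and let $u=\sm\cE\partial_x^{\gamma'}J$ with $|\gamma'|\le3$.
\begin{itemize}
\item[(a)] $\|\chi_Ru\|_{L^2}+\|\chi_Ru\|_-\lx R^{1/2}$, and $\|u^r\|_{L^2}+\|u^r\|_-\lesssim T_1^{a-1/2}$.
\item[(b)] For large $\tau_0$, the part of $u$ with $|\tau|\lesssim\tau_0$ is $\lx\tau_0^{2\delta}\ell^{3/2}R^{-3/2}$ on the annulus $R$. The remaining part is $O(\tau_0^{-1/3})$ in $L^2_tH^2_x$.
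\item[(c)] $\cI_R(u)\lx\ell^{3/2}R^{-1}$, and $\cI_R(u^{osc})\lx\ell^{3/2}(R\la v\ra)^{-1}$.
\item[(d)] Suppose that $u$ is a regular part and $m=1$. Alternatively, suppose that $u$ is an oscillatory part, and that $\fd\gtrapprox m$ and $|k|\gtrapprox1$ on $\operatorname{supp}\sm$, with $m\le1$. Then
$$\|\chi_Ru\|_-\lx R^{1/2}(1+Rm)^{a-1},\qquad\cI_R(u)\lx\ell^{3/2}R^{-1}(1+Rm)^{a-1/2}.$$
\end{itemize}
\end{lemma}

\begin{proof}
The bounds on $u^r$ in (a) and the last claim in (b) follow from \eqref{atom} and \eqref{symbol}.

Using a partition of unity, write $\xi=\nu\varsigma$, with $\varsigma\in\pm\Sigma$ where $\zeta^*\le\frac12$, and $\varsigma\in S^3$ where $\zeta^*\ge\frac14$. In both regions, the derivatives in $\varsigma$ are combinations of the $Z^*$. With $\wh u_\nu=\wh u(\nu\,\cdot)$, Lemma \ref{extension} gives
\begin{equation}\label{leaves}
|u|\lesssim R^{-3/2}\int\nu^{3/2}\|\wh u_\nu\|_B\,d\nu,\qquad\cI_R(u)\lesssim\frac1{R\la v\ra}\int\nu\,\|\wh u_\nu\|_B\,d\nu .
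\end{equation}
We apply \eqref{leaves} to dyadic pieces in $|k|/|\xi|$. There are $O(\log(2+\nu R))$ of them, since the cap $|k|/|\xi|\le(\nu R)^{-1}$ can be bounded by its area. Sobolev's inequalities show that, for a bump function $\varphi$ at any scale,
\begin{equation}\label{bump}
\|g\|_{L^\infty}+\|\varphi g\|_B\lesssim\ell^{3/2}\big(\|g\|_{L^2}+\ell^{-2}\|g\|_{H^2}\big).
\end{equation}
So the singularity of the symbols at $k=0$ costs only a logarithm.

\emph{Oscillatory part.} Let $G(\nu)$ be the sum over $|\alpha|\le2$ of the $L^2_\varsigma$ norms of $\ell^{-|\alpha|}w_{T_1}Z^{*\alpha}(\partial_x^{\gamma'}J)^\wedge$. Then $\|G\|_{L^2}\lesssim1$. Also $\|G\|_{L^\infty}\lesssim T_1^{1/2}$, because $\partial_\nu$ costs $T_1$. If $\fd\gtrapprox m$ on the support, with $m\ge0$, we get
$$\ell^{-3/2}\|\wh u_\nu\|_B+\|\wh u_\nu\|_{L^2}\lx\frac{(1+T_1y)^a}{T_1^{1/2}\,y}\,G(\nu),\qquad y=|\nu-1|+m+\varepsilon .$$
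The integral of the right side is $\lx(1+T_1m)^{a-1/2}$. Together with \eqref{leaves} and $\|u(t)\|_{L^2_x}\lesssim\int\|\wh u_\nu\|_{L^2}d\nu$, this proves (a)--(c).

For (d) we may assume that $Rm$ exceeds a large power of $\Lambda$. If $T_1\ge R/\Lambda$, the impulse bound follows from the same computation, and $\|u\|_{L^2}\lx T_1^{1/2}(T_1m)^{a-1}$. If $T_1<R/\Lambda$, each derivative of $\wh u$ costs at most $R/\Lambda$, so $u$ is negligible on the annulus $R$.

\emph{Regular part.} First exclude the frequencies $|\xi|\gg1$ of rough atoms. The Cauchy--Schwarz inequality in \eqref{leaves} then gives (b), and $\cI_R(u)\lx\ell^{3/2}R^{-1}T_1^{a-1/2}$. This proves (c), and also (d) when $T_1\gtrapprox R$.

For a rough atom with $T_1\gtrapprox R$, we have $\|u\|_{L^2_tL^\infty_x}\lesssim T_1^{a-1/2}$, and the part with $|\tau|\lesssim\tau_0$ is $O(\tau_0^\delta)$. Since $\ell=T_1$, this gives (b)--(d).

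Finally, let $R/T_1$ exceed a large power of $\Lambda$, for any atom. The frequencies $|k|\ge\Lambda^C/R$ contribute negligibly to the annulus $R$, by integration by parts. Since $\wh J$ is smooth at scale $1/T_1$, the remaining part has $L^2$ and $\|\cdot\|_-$ norms $\lx(T_1/R)^{3/2}T_1^{a-1/2}\le R^{a-1/2}$. Bernstein's inequality in $x$ gains a further factor $R^{-3/2}$, and (b)--(d) follow.
\end{proof}

A field is \emph{admissible} if it is a sum of boundedly many fields of the form
$$\epsilon\sum_{\ell\le T_1}T_1^{-b'}\ell^{-\beta}\,\sm_{T_1,\ell}\,\cE J_{T_1,\ell},$$
where the $\sm_{T_1,\ell}$ are real causal multipliers of size and cost $O(1)$. The bounds of Lemma \ref{linear} can be summed over the atoms, with $\Lambda=(2RT_1)^\delta+2$. In particular, by (b),
\begin{equation}\label{L1}
\int_{|s|\lesssim R}\|\chi_R\partial_x^{\gamma'}E(s)\|_{L^\infty_x}\,ds\lesssim\epsilon R^{-1/2+C\delta},\qquad|\gamma'|\le3 .
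\end{equation}
A point $p$ of a line is \emph{resonant} if $p\in\cC_1$ and $|d\theta(p)\cdot\bv|\le\la p\ra^{-b}$. By Lemma \ref{tangency}, if a line has a resonant point in a large annulus $R$, then all its resonant points there lie in a segment of length $O(R^{1-b})$.

\begin{proposition}\label{impulse}
Let $E$ be admissible and $|\gamma'|\le3$, and consider a segment in the annulus $R$.
\begin{itemize}
\item[(a)] The impulse of $\partial_x^{\gamma'}E$ is $O(\epsilon R^{-1+C\delta})$. It is $O(\epsilon R^{-1-b/3})$ if the segment has no resonant point.
\item[(b)] Let $p_1$ be a resonant point of the segment, $\omega\in\RR^3$ a unit vector, and $|\gamma'|\le2$. Then the impulse of $(\omega\cdot\nabla_x)\partial_x^{\gamma'}E$ is
$$\lesssim\epsilon R^{-1+C\delta}\,|\omega\cdot\nabla_x\theta(p_1)|+\epsilon R^{-1-b/3}.$$
\end{itemize}
\end{proposition}

\begin{proof}
The first bound is Lemma \ref{linear}(c). For the others we may take $R$ large. By Lemma \ref{linear}(c) and (d), the following contribute $O(\epsilon R^{-1-b/3})$: the regular part, the atoms with $\ell\ge R^{1/2}$ or $T_1\ge R^{b/b'}$, and the whole field if $|v|\ge R^b$. We exclude these cases.

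Split the frequencies smoothly according to whether $|\xi\cdot\bv|\ge R^{-2b}$, by a multiplier of cost $R^{3b}$. The first piece is $\sT u$ for a function $u=O(R^{-3/2+9b}\ell^{3/2})$, because \eqref{leaves} uses only two derivatives of the multiplier. Its impulse is a difference of two values of $u$, which is acceptable. In the second piece $|k|\gtrsim R^{-b}$, so each derivative in $\varsigma$ costs $O(R^{1/2})$. By nonstationary phase in $\varsigma$, only the directions with $|\varsigma\mp d\theta(p)|\le R^{-1/4}$ contribute at a point $p$, and then $p$ is resonant. This proves (a).

For (b), first separate the directions $|\varsigma\mp d\theta(p_1)|\lesssim R^{-b}$. On this cap, $\omega\cdot k$ times the cutoff is a bump function of size $O(|\omega\cdot\nabla_x\theta(p_1)|+R^{-b})$, and we use \eqref{leaves} and \eqref{bump}. To the other directions we apply the splitting above. The second piece is now negligible on the whole segment.
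\end{proof}

\subsection{Causal smoothing}

For $y>0$ put
$$\Gamma(y)=\Big(1-\Big(\frac{i\tau}{y+i\tau}\Big)^{2N}\Big)^{2N}.$$
This symbol is causal, and it satisfies $|1-\Gamma|\lesssim\min(1,|\tau|/y)^{2N}$ and $|\Gamma|\lesssim\min(1,y/|\tau|)^{2N}$. Given $T$, $\Lambda$ and $\ell\le T$, we use the following multipliers of cost $O(1)$:
$$\cut_0=P_{\le\Lambda}\,\Gamma(T^{600}+|k|),\qquad
\cut_\ell=\begin{cases}\Gamma(\ell|k|)\,\Gamma(\ell/T_1+|k|)&\text{on rough $(T_1,T_1)$-atoms},\\ \Gamma(\ell|k|)&\text{on the other atoms}.\end{cases}$$

\begin{lemma}\label{smoothing}
Let $J$ be a $(T_1,\ell')$-atom with $\Lambda^4\ell'\le\ell$. Let $W$ be a word with $n\le N$ letters $Z$ or $\partial_t$, and $n'\le2N$ letters $\partial_x$. If $T^\delta\le\Lambda\le T$ and $R\lx T$, then
$$\cI_R(W\cut_0\cut_\ell\cE J)\lx\ell'^{3/2}R^{-1}\ell^n\Lambda^{C(n+n')}.$$
\end{lemma}

\begin{proof}
Commute the translations to the right and apply Lemma \ref{duality}. The factors $c(p)$ have bounded variation along lines, so they do not affect impulses. Because $\Gamma$ vanishes to high order, each factor $|\xi|/|k|$ from \eqref{symbol} is effectively at most $\ell$, and each factor $\tau$ is at most $\ell\Lambda$. On a rough atom, $Z^*$ costs $T_1|\xi|$, which is effectively $O(\ell)$. On any other atom, it costs $\ell'$. The proof of Lemma \ref{linear}(c) now applies, as long as two more fields $Z^*$ are available. If $n>N-2$, we first replace two letters $Z$ by $\la p\ra\partial_p$. The loss $R^2$ is then absorbed by $\Lambda^n$.
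\end{proof}

\section{Characteristics}

\subsection{Particle trajectories}

Let $E$ be admissible. We divide $\{s\ge0\}$ into dyadic \emph{blocks} $\{\la s\ra\sim R\}$. We write $[h]_R$ for the supremum of $|\int_Ih\,ds|$ over the subintervals $I$ of a block.

\begin{lemma}\label{flow}
Let $(X,V)$ be a characteristic.
\begin{itemize}
\item[(a)] On the block $R$, the velocity varies by $O(\epsilon R^{-1+C\delta})$. For any function $u$,
$$[u(s,X)]_R\lesssim R^{C\delta}\big(\cI(u)+\cI(\nabla_xu)\big),$$
where $\cI$ is the largest impulse, over the block, along the translates of a tangent line by at most $O(R^{C\delta})$.
\item[(b)] If $\ddot y=\nabla_xE(s,X)\,y+h$ on $[0,t]$, then
$$\sup_{0\le s\le t}\big(|y|+\la s\ra|\dot y|\big)\lesssim\la t\ra^{C\delta}\Big(|y(t)|+\la t\ra|\dot y(t)|+\sup_RR\,[h]_R\Big).$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $X=x_s+Y$, where $x_s$ is a tangent line, and set $\Phi(s,y)=\int_{s_0}^su(s',x_{s'}+y)\,ds'$. Then
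\begin{equation}\label{abel}
\int_{s_0}^{s_1}u(s,X)\,ds=\Phi(s_1,Y(s_1))-\int_{s_0}^{s_1}\nabla_y\Phi(s,Y)\cdot\dot Y\,ds .
\end{equation}
Call an interval $I$ \emph{short} if the impulses of $E,\nabla E,\nabla^2E$ over $I$, along the unit translates of a tangent line, are at most $K$ with $|I|K\ll1$. By \eqref{abel} and a continuity argument, $\|Y\|_{BV(I)}\le1$ on such an interval. The integrals of $E$ and $\nabla E$ along the true trajectory are then $O(K)$.

By Proposition \ref{impulse}(a), the block is a union of $O(R^b)$ short intervals. So $V$ varies on it by $O(\epsilon R^{-1+2b})$. By Lemma \ref{tangency}, the resonant points of all the tangent lines and their unit translates then lie over a single interval of length $O(R^{1-b})$. This interval is short with $K\lesssim\epsilon R^{-1+C\delta}$. The two complementary intervals are short with $K\lesssim\epsilon R^{-1-b/3}$. This proves the bound on $V$, and \eqref{abel} gives the rest of (a).

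Call the block \emph{resonant} if such resonant points exist. Only boundedly many blocks are resonant. Indeed, after a large resonant block $R$, the velocity is almost constant and $X-sV$ changes by $O(s^{2b})$. Let $s\gg R$. If $|V|$ is large, the particle is then outside $\cC_1$. Otherwise $|X-sV|\ll s$, and Lemma \ref{tangency} excludes a resonance.

For (b), let $n(s)=|y-s\dot y|+\la s\ra|\dot y|$. The free flow does not increase $n$ backward in time. On a short interval $I$, integration by parts shows that $\dot y$ changes by $O(K\|y\|_{BV(I)}+[h]_R)$, and that $y-s\dot y$ changes by $O(R)$ times this. Since $|I|K\ll1$, we have $\|y\|_{BV(I)}\lesssim n+R[h]_R$, with $n$ evaluated at the right endpoint. Thus, across $I$, the quantity $n$ becomes at most $(1+O(RK))(n+O(R[h]_R))$. The product of the factors $1+O(RK)$ is $O(\la t\ra^{C\delta})$.
\end{proof}

It follows that $|v^--v|\lesssim\epsilon$ and
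\begin{equation}\label{gradf}
\la t\ra|\nabla_xf|+|\nabla_vf|\lesssim\la t\ra^{1+C\delta}\la v\ra^{-N_0/2}.
\end{equation}
The derivative of $f$ with respect to the field, in the direction $e$, is
\begin{equation}\label{deltaf}
f'(t,x,v)=-\int_{-\infty}^t(e\cdot\nabla_vf)(s,X(s),V(s))\,ds .
\end{equation}
Since the flow preserves measure, we obtain the following crude bounds for admissible $E,E'$:
\begin{align}
\|\chi_T(\cN[E]-\cN[E'])\|_{L^2}&\lesssim T^3\sup_R\min(1,T/R)^{10}\|\chi_R(E-E')\|_{L^2},\label{crude}\\
\|\chi_T\cN[E]\|_{L^2}&\lesssim\min(\epsilon T^4,\epsilon^2T^C).\label{quadratic}
\end{align}
The quadratic bound comes from Taylor's formula and \eqref{L1}.

In estimating $\cN[E]$ on the annulus $T$, we may cut off $f^{in}$ to $|v|\le2\Lambda$ and $f_0$ to $|x|\le2\Lambda$, with a negligible error. \emph{We do so from now on.} Along the relevant trajectories, $\la p_s\ra$ and $\la x^-\ra+|s|$ then agree up to powers of $\Lambda$, and only the region $\la p\ra\lx T$ matters.

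Let $S_0$ be a large power of $\Lambda$. We decompose $f^{in}$ into a \emph{core}, supported in $\la x\ra\lesssim S_0$, and pieces of $\mu$ supported in $\la x\ra\sim S$, for $S\ge S_0$. Suppose that a piece $g^{in}$ satisfies $|\partial_x^\alpha\partial_v^\gamma g^{in}|\lx mS^{-|\alpha|}$ for $|\alpha|+|\gamma|\le2$. Suppose also that $\cI_R(\partial_x^{\gamma'}E)\lx\varkappa/R$ for $|\gamma'|\le2$, for $R\gtrapprox S$, and for velocities near the support of $g^{in}$. The value $\varkappa=1$ is always allowed. Let $g$ and $g^0$ be the transports of $g^{in}$ by the true and the free flow, and put $R_s=S+|s|$.

Apply Lemma \ref{flow}(b) to $\nabla_xX$ and $\nabla_vX$, and insert the result in their equations. This shows that $(x^--x+sv,\ S(v^--v))$, as a function of $(x,v)$ at time $s$, is $\lx\varkappa$ together with its derivatives $\nabla_x$ and $R_s^{-1}\nabla_v$. Consequently,
\begin{equation}\label{piece}
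\begin{gathered}
|\nabla_xg|+R_s^{-1}|\nabla_vg|\lx m/S,\\
|g-g^0|+|\nabla_x(g-g^0)|+R_s^{-1}|\nabla_v(g-g^0)|\lx m\varkappa/S .
\end{gathered}
\end{equation}
The first line holds for the core with $m=S=1$. Likewise, the deviation $Y$ of a trajectory from its tangent line at a final time satisfies
\begin{equation}\label{Ybound}
|\dot Y(s)|\lx\varkappa/R_s,\qquad\|Y\|_{BV}\lx\varkappa\qquad(s\ge-\Lambda^C).
\end{equation}

\subsection{Propagation of the oscillatory structure}

\begin{proposition}\label{regular}
Let $E$ be admissible. The following bounds hold on the annulus $T$.
\begin{itemize}
\item[(a)] If $E$ has $x$-frequencies $O(\lambda)$, then $|\partial_x^\gamma\cN[E]|\lx\epsilon T^C(\lambda\Lambda^C)^{|\gamma|}$ for $|\gamma|\le N$.
\item[(b)] Suppose that $\cI_R(WE)\lx\epsilon R^{-1}\ell^n\Lambda^{C(n+n')}$ for the words $W$ of Lemma \ref{smoothing}, with $\ell\le T$. Then $|Z^\alpha\partial_x^\gamma\cN[E]|\lx\epsilon T^C(\ell\Lambda^C)^{|\alpha|}$ for $|\alpha|\le N$ and $|\gamma|\le6$.
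\end{itemize}
\end{proposition}

\begin{proof}
We begin with (b). Let $p_s$ be the line through $(t,x)$ with velocity $v$. The deviation $Y(s;t,x,v)$ solves
\begin{equation}\label{Yeq}
\ddot Y=E(p_s+(0,Y)),\qquad Y=\dot Y=0\ \text{ at }s=t .
\end{equation}
We call a function of $(t,s,x_0,v)$ a \emph{symbol of size $M$} if it is $\lx M$ and remains so, up to a factor $\Lambda^C$ for each derivative, under the fields $\la p_t\ra\partial_t$, $\la p_s\ra\partial_s$, $\la x_0\ra\partial_{x_0}$ and $\partial_v$.

\emph{Lifting a vector field.} Let $s_1(x_0,v)$ be the critical time of $\theta$ on the line, multiplied by a cutoff. The cutoff equals one when the critical point has norm $\ge1$ and lies in a fixed conic neighborhood of $\cC_1$. By Lemma \ref{tangency} and the implicit function theorem, $s_1$ is a symbol of size $\la x_0\ra$. Given $Z=(Z^t,Z^x)$, set
$$q(s)=(Z^x-vZ^t)(p_s),\quad A=\frac{q(t)-q(s_1)}{t-s_1},\quad r(s)=q(s_1)+(s-s_1)A-q(s).$$
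The difference quotients $A$ and $r/(s-s_1)$ are symbols of size one, and the second vanishes at $s=t$. The divergence of $A$ in $v$ at fixed $(t,x)$ is also a symbol of size one, because $t\,\partial_{x_0}A$ is. Put
$$\varpi=-(1-\zeta(p_s))\,\frac{\nabla_x\theta(p_s)\cdot r(s)}{\partial_s\theta(p_s)},$$
cut off to $|p_s|\ge2$. By Lemma \ref{tangency}, wherever the denominator is small, it equals $s-s_1$ times a factor of modulus $\gtrsim1/|p_s|$. So $\varpi$ is a symbol of size $\la p_s\ra$, and it vanishes at $s=t$. In the variables $(t,x,v,s)$, define
$$\tilde Z=Z+A\cdot\nabla_v+(Z^t(p_s)+\varpi)\,\partial_s .$$
This field is tangent to $\{s=t\}$. It preserves symbols, since $\tilde Zx_0=q(s_1)-s_1A$. Moreover,
$$\tilde Zp_s=Z(p_s)+(0,r)+\varpi\bv .$$
For large $|p_s|$, the last two terms add up to $\zeta\,(0,r)$ plus $1-\zeta$ times a vector that annihilates $\theta$. Hence $\tilde Zp_s$ is a combination of the fields $Z$ and of translations, with coefficients that are symbols of size one. The fields $\partial_x$ are their own lifts.

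\emph{Induction.} Let $\tilde W$ be a word in $\tilde Z$ and $\partial_x$, and apply it to \eqref{Yeq}. Note that $Z(p_s+(0,Y))-Z(p_s)$ is a translation of size $O(|Y|)\lx1$. We find that $y=\tilde WY$ solves the equation of Lemma \ref{flow}(b) with zero data at $s=t$. The source $h$ is a sum of terms
$$c\,(WE)(s,X)\prod_i\tilde W_iY,\qquad c\,\partial_s^2\tilde W_1Y,\qquad c\,\la s\ra^{-1}\partial_s\tilde W_1Y .$$
The words $\tilde W_i$ are shorter than $\tilde W$. The coefficients $c$ have $BV$ norm $\lx\Lambda^{C|\tilde W|}$ on each block. Each letter $\tilde Z$ of $\tilde W$ produces at most one letter $\tilde Z$ in the $\tilde W_i$, or one letter $Z$ or $\partial_t$ in $W$.

We now use Lemma \ref{flow} and the inequality $[ch]_R\lesssim\|c\|_{BV}[h]_R$. By induction, if $\tilde W$ has $j\ge1$ letters of which $n$ are $\tilde Z$, then
$$|\tilde WY|+\la s\ra|\partial_s\tilde WY|+R\,[\partial_s^2\tilde WY]_R\lesssim\epsilon\,\ell^n\Lambda^{C(2j-1)} .$$
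The exponent $2j-1$ leaves room for the loss at each step, so $C$ does not depend on $j$.

Now $v^-=v+\dot Y$ and $x^-=x_0+Y-s\dot Y$ for $s\le0$. Also
$$Z\int h\,dv=\int(\tilde Z+\operatorname{div}_vA)\,h\,dv$$
for functions $h(t,x,v)$. The chain rule gives (b) for the moments of $f-f^{in}(x_0,v)$, the factors $\la x_0\ra$ being absorbed by the decay of $f_0$. The linear term in $\cN$ is differentiated in the same way.

For (a), no lift is needed. Proposition \ref{impulse}(a) and Lemma \ref{flow}(a) give $[\partial_x^\gamma E(s,X)]_R\lx\epsilon R^{-1}\lambda^{(|\gamma|-2)_+}$. The same induction bounds $\partial_x^\gamma Y$ by $\epsilon\lambda^{|\gamma|-1}\Lambda^{C(2|\gamma|-1)}$.
\end{proof}

\section{Particle--wave interaction}

\subsection{Velocity averaging}

For functions of time, let $\|h\|_*=\|h\|_{\dot H^{-\sigma}(\RR)}$. Since $\sigma<\frac12$, multiplication by the indicator of a half-line is bounded in this norm. The Fourier transform of $\mathbf 1_{[0,L]}$ is $O(L^{2\delta}|\tau|^{-2\sigma})$. Hence, for functions supported in $|s|\lx T$,
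\begin{equation}\label{young}
\begin{gathered}
\|ch\|_*\lesssim\|c\|_{BV}\|h\|_*,\qquad\Big|\int_Ih\Big|\lx\|h\|_*,\\
\Big|\iint_{s<t}h_1(s)h_2(t)\,dsdt\Big|\lx\|h_1\|_*\|h_2\|_* .
\end{gathered}
\end{equation}

\begin{lemma}\label{averaging}
Let $u$ have $x$-frequencies $O(\lambda)$, with $\lambda\ge1$. For $z=(x_0,v)$ with $|v|\lx1$, let $u_z(s)=u(s,x_0+sv+Y(s,z))$, where $Y$ is measurable and $\lambda\|Y(\cdot,z)\|_{BV}\lx1$. Then
\begin{itemize}
\item[(a)] $\displaystyle\int_{|v-v_*|\le r}\|u_z\|_*^2\,dz\lx r^2\|u\|_-^2$;
\item[(b)] $\displaystyle\int_{|x_0|\lx S}\|\mathbf 1_{S+|s|\sim R}\,u_z\|_*^2\,dz\lx(S/R)^2\|u\|_-^2$;
\item[(c)] $\displaystyle\int_{|x_0|\lx1}\|\mathbf 1_{s\sim R}\,u_z\|_*^2\,dz\lx R^{-2}\|\fd^a\wh u\|_{L^2}^2$, if $u$ is an oscillatory part.
\end{itemize}
\end{lemma}

\begin{proof}
By the sampling theorem, $u(s,x+Y)=\sum_{n\in\mathbb Z^3}u(s,x+n/\lambda')\Psi(\lambda'Y-n)$, with $\lambda'\sim\lambda$ and $\Psi$ a Schwartz function. We have $\sum_n\sup_z\|\Psi(\lambda'Y-n)\|_{BV}\lx1$, and the right sides of (a)--(c) are translation invariant. So we may take $Y=0$.

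By Plancherel's theorem, $\int\|u_z\|_*^2dx_0=c\int|\xi\cdot\bv|^{-2\sigma}|\wh u|^2d\xi$. Also $\int_{|v-v_*|\le r}|\xi\cdot\bv|^{-2\sigma}dv\lx r^2|\xi|^{-2\sigma}$. This proves (a), and (b) when $R\sim S$.

If $R\gg S$, rescale to $|s|\sim1$ and localize $u$ to $|x|\lx1$. The map $(s,x)\mapsto(1/s,x/s)$ sends lines to lines and exchanges $x_0$ with $v$. It changes the Sobolev norms by at most powers of $\Lambda$. So (b) follows from (a) with $r=\Lambda^CS/R$.

For (c), fix $x_0$ and translate it to $0$. The map $u\mapsto h(y,v)=e^{2y}u(e^y\bv)$ is an isometry of $L^2(t>0)$. It turns the generator $\mathsf D$ of dilations into $-i\partial_y$. Therefore
$$\int\|\mathbf 1_{s\sim R}\,u_z\|_*^2\,dv\lesssim R^{-2}\|\la\mathsf D\ra^{-\sigma}u\|_{L^2}^2=cR^{-2}\|\la\mathsf D\ra^{-\sigma}\wh u\|_{L^2}^2 .$$
The last norm is an $H^{-\sigma}$ norm in $\log\nu$. By the dual of Hardy's inequality, it is $\lesssim\||\nu-1|^\sigma\wh u\|_{L^2}\lesssim\|\fd^a\wh u\|_{L^2}$.
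\end{proof}

\subsection{The linearized current}\label{sec-setting}

For the rest of this section, $T$ is large and $\Lambda=T^{300/N_1}$. All atoms have $T_1\le T^{400/b'}$. The background $E$ is admissible, and its multipliers contain the factor $\cut_0$. By Lemma \ref{linear}(b), $|E|+|\nabla_xE|\lx\la p\ra^{-3/2}$ on the relevant region.

A \emph{test function} is a four-vector $\psi$ that has $x$-frequencies $\lx1$, is negligible outside the annulus $T$, and satisfies $\|w_T^{-1}\wh\psi\|_{L^2}\lx1$. Thus $\|\psi\|_{L^2}+\|\psi\|_-\lx T^{1/2}$. For the part of $\psi$ where $\fd\gtrapprox m$, there is an additional factor $(Tm)^{-a}$.

We further decompose the pieces of $\mu$ outside the core, according to $\mu(v)\sim m$ for $1/T<m\lesssim1$, and $\mu(v)\lesssim m$ for $m=1/T$. Since $\mu^{1/N_0}$ is Lipschitz and $S\ge S_0$, the particles of a piece with $m>1/T$ keep their velocities well inside $\mathcal V_m=\{|v|\le3\Lambda,\ \mu(v)\ge m/8\}$.

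For such $m$, choose a multiplier $\Theta_m$ of cost $\lx1$ with two properties.
\begin{itemize}
\item $1-\Theta_m$ is supported in the part of $\operatorname{supp}\chi^{osc}$ where $|\xi\cdot\bv|\ge\Lambda^{-2}$ for all $v\in\mathcal V_m$.
\item $\Theta_m-(1-\chi^{osc})$ is supported where $|\xi\cdot\bv|\le2\Lambda^{-2}$ for some $v\in\mathcal V_m$.
\end{itemize}
On the second set, $|k|\gtrsim\Lambda^{-1}$ and $\fm(\xi)\gtrsim m$, so that $\fd\gtrapprox m$ by Lemma \ref{lemD}(c). In other words, waves that resonate with many particles are strongly damped. We put $\Theta_{1/T}=1$.

Apply Lemma \ref{linear}(d) to $\Theta_mE$, and Lemma \ref{linear}(b) to $\sT^{-1}(1-\Theta_m)E$. This shows that \eqref{piece} and \eqref{Ybound} hold for the piece $(S,m)$ with
$$\varkappa=(1+Sm)^{a-1/2}.$$

By \eqref{deltaf}, the pairing $\la\cN'[E]e,\psi\ra$ is a sum of $\lx1$ terms $\cB_0-\cB$, one for each piece, where
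$$\cB(e,\psi)=\int dz\iint_{s<t}(e\cdot\nabla_vg)(s,X(s),V(s))\ \psi(t,X(t))\cdot(1,V(t))\,dsdt .$$
The form $\cB_0$ is defined in the same way with $g^0$ and the free flow, omitting $f_0$ in the core. Trajectories may be labeled by their tangent line $z$ at any fixed time. Unless stated otherwise, we use a time beyond the support of $\psi$. The fields $e$ below have $x$-frequencies $O(\Lambda)$, and their norms are taken after a smooth localization to $\la p\ra\lx T$.

\begin{lemma}\label{deviation}
Let $e$ be negligible for $t<-\Lambda^C$. For the core,
\begin{equation}\label{core}
|\cB|+|\cB_0|\lx T^{-1/2-a}\|e\|_- .
\end{equation}
For the piece $(S,m)$,
\begin{equation}\label{dev}
|\cB-\cB_0|\lx m\varkappa\,\frac ST\,\|\psi\|_-\max_{S\lx R\lx T}\|\chi_Re\|_- .
\end{equation}
\end{lemma}

\begin{proof}
Along a trajectory, $\frac d{ds}\nabla_vg=-\nabla_xg$. By \eqref{piece}, the function $R_s^{-1}\nabla_vg$ therefore has $BV$ norm $\lx m/S$. Its difference from $R_s^{-1}\nabla_vg^0$, evaluated on the tangent line, has $BV$ norm $\lx m\varkappa/S$. On the support of $\psi$, the variation of $V$ is $\lx T^{-1/2}\lx\varkappa$, by \eqref{L1}. Finally, write
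$$e(s,X)-e(s,x_s)=Y\cdot\int_0^1\nabla_xe(s,x_s+y'Y)\,dy',$$
and similarly for $\psi$. By Lemma \ref{averaging}(b), the $L^2(dz;\|\cdot\|_*)$ norms of $R_se_z$ and $\psi_z$ are $\lx S\max_R\|\chi_Re\|_-$ and $\lx(S/T)\|\psi\|_-$, and the same holds for their $x$-gradients. Now \eqref{young} and \eqref{Ybound} give \eqref{dev}.

For the core, no cancellation is needed. We use Lemma \ref{averaging}(b) for $e$ and $\psi^r$, and Lemma \ref{averaging}(c) for $\psi^{osc}$. Both parts of $\psi$ contribute $\lx T^{-1}T^{1/2-a}$.
\end{proof}

\subsection{Nonresonant particles}

\begin{lemma}\label{nonresonant}
Consider a piece $(S,m)$. Suppose that $e=\sT^2d$ for the velocities of this piece, where $d(p,v)$ is negligible for $t<-T^{1/2}$. Let $\mathsf A$ be the $L^2(\la p\ra\lx T)$ norm of $\sup_v(|d|+|\sT d|+|\nabla_vd|+|\nabla_v\sT d|)$. Then
$$|\cB-\cB_0|\lx T^{-1/2-a}\mathsf A .$$
\end{lemma}

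\begin{proof}
Let $h=\sT d\cdot\nabla_vg+d\cdot\nabla_xg$. A direct computation gives
\begin{gather*}
(\sT+E\cdot\nabla_v)h=e\cdot\nabla_vg+\mathsf R,\\
\mathsf R=(E\cdot\nabla_v\sT d-d\cdot\nabla_xE)\cdot\nabla_vg+(E\cdot\nabla_vd)\cdot\nabla_xg .
\end{gather*}
For the free flow, the same identity holds with the corresponding function $h^0$ and no remainder. Hence
$$\cB-\cB_0=\iint(h-h^0)\,\psi\cdot\bv\,dpdv-\iint\mathsf R(s,z)\Big(\int_s^\infty\psi\cdot(1,V)\,dt\Big)dsdz .$$
At a point of the annulus $R$, the velocities of the piece form a set of measure $\lx(S/R)^3$. In the first term, we integrate $\nabla_v(g-g^0)$ by parts and use \eqref{piece}. This term is then $\lx m\varkappa S^{-1}(S/T)^3\mathsf AT^{1/2}\lx T^{a-1}\mathsf A$.

On the annulus $R$, the remainder satisfies $\|\mathsf R\|_{L^2_{s,z}}\lx mS^{-1}R^{-1/2}(S/R)^{3/2}\mathsf A$. Hence $\|\mathsf R\|_{L^1_sL^2_z}\lx m\mathsf A/S$. By \eqref{young} and Lemma \ref{averaging}(b), the contribution of $\Theta_m\psi$ is
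$$\lx\frac{m\mathsf A}S\cdot\frac ST\,T^{1/2}(Tm)^{-a}\lesssim T^{-1/2-a}\mathsf A .$$
For the rest, write $(1-\Theta_m)\psi\cdot\bv=\sT\tilde\psi$. Then $\sup_v(|\tilde\psi|+|\nabla_v\tilde\psi|)$ is negligible outside the annulus $T$ and has $L^2$ norm $\lx T^{1/2}$. The inner integral equals $-\tilde\psi(s)-\int_s^\infty E\cdot\nabla_v\tilde\psi\,dt$. By the Cauchy--Schwarz inequality, these two terms contribute $\lx T^{-1}\mathsf A$ and $\lx T^{-3/2}\mathsf A$.
\end{proof}

When we apply this lemma, $d$ is defined by the multiplier $-(\xi\cdot\bv)^{-2}$, and the supremum in $v$ is controlled by Sobolev's inequality.

\subsection{Resonant particles and echoes}

The previous lemmas give no gain when $S\approx T$ and $m\approx1/T$. This is the critical interaction described in the introduction.

\begin{lemma}\label{echo}
There is an absolute constant $0<\eta<a/10$ with the following property. If $S\ge T^{1-\eta}$ and $Sm\le T^\eta$, and if $e$ and $\psi$ are oscillatory parts with $L^2$ norms $\lx T^{1/2}$, then $|\cB-\cB_0|\lx T^{-\eta}$.
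\end{lemma}

\begin{proof}
Let $\eta\ll\eta_1\ll b$. Decompose $e=\sum e_i$ and $\psi=\sum\psi_j$ by a smooth partition of unity in time, with intervals $I_i$ of length $T^{1-\eta_1}$. All the functions below have frequencies $|\xi|\sim1$, up to negligible errors. So $\|\cdot\|_-$ may be replaced by the $L^2$ norm. Note that $mT\le T^{2\eta}$.

\emph{Nearby times, $|i-j|\le3$.} Label the trajectories by their position $(x,v)$ at a time $t_*\in I_i$. On $I_i\cup I_j$, the deviations $Y$ and $V-v$ have $BV$ norms $\lx T^{\eta-\eta_1}$. The variations of $\nabla_vg$ and $\nabla_vg^0$ along their trajectories are $\lx mT^{\eta-\eta_1}$. So, up to an error $\lx mT^{C\eta-\eta_1}\|e_i\|_{L^2}\|\psi_j\|_{L^2}$, the difference $\cB-\cB_0$ equals
$$\int\nabla_v(g-g^0)(t_*,x,v)\cdot\Big(\iint_{s<t}e_i(s,x+(s-t_*)v)\,\psi_j(t,x+(t-t_*)v)\cdot\bv\,dsdt\Big)dxdv .$$
We integrate by parts in $v$, which costs $T^{1-\eta_1}$, and use $|g-g^0|\lx m/S$. This term then obeys the same bound as the error. The sum over $i,j$ is $\lx T^{C\eta-\eta_1}$.

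\emph{Distant times.} Fix $i,j$ with $|i-j|>3$, and write $\lesssim_*$ for a bound up to a factor $T^{C\eta_1}$. With $L=T^{b/4}$, we show that
\begin{equation}\label{far}
|\cB(e_i,\psi_j)|\lesssim_*L^{-1/10}.
\end{equation}
The case $E=0$ gives the same bound for $\cB_0$. Since there are $\lesssim_*1$ pairs $(i,j)$, the lemma follows.

Cut the space of lines, by a smooth partition of unity, into tubes $Q$ of width $T/L$ in $x_0$ and $1/L$ in $v$, with central velocities $v_Q$. If a line of the doubled tube has a resonant point $p_Q$, put $n_Q=d\theta(p_Q)$. Otherwise put $n_Q=0$. Let $\sw=(\sw^t,\sw^x)$ be a unit vector orthogonal to $n_Q$, and let $\bar\sw=\sw^x-v_Q\sw^t$. By Lemma \ref{tangency}, every resonant point $p_1$ of the tube satisfies $|d\theta(p_1)-n_Q|\lesssim_*1/L$. Since $\bar\sw\cdot\nabla_x\theta=d\theta\cdot\sw-\sw^t\,d\theta\cdot\bv_Q$, Proposition \ref{impulse} gives
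\begin{equation}\label{transverse}
\text{the impulses of }(\bar\sw\cdot\nabla_x)\partial_x^{\gamma'}E\text{ in the tube are }\lesssim_*(TL)^{-1},\qquad|\gamma'|\le2 .
\end{equation}

At least one of $I_i,I_j$ is at distance $\gtrsim T^{1-\eta_1}$ from the time of $p_Q$. We treat the tubes for which $I_i$ has this property or $n_Q=0$. For the others, exchange the roles of $(s,e_i)$ and $(t,\psi_j)$. Let $\xi_\perp$ be the projection of $\xi$ on $n_Q^\perp$, and split $e_i$ at $|\xi_\perp|=L^{-2/5}$:
$$e_i=e_Q+\sum_{\sw}\sw\cdot\nabla_p\Phi_{Q,\sw}.$$
Here $\sw$ runs over an orthonormal basis of $n_Q^\perp$. The function $e_Q$ has frequencies $|\xi_\perp|\lesssim L^{-2/5}$, and it is negligible if $n_Q=0$. The functions $\Phi_{Q,\sw}$ are obtained from $e_i$ by multipliers of size $L^{2/5}$. All these multipliers have kernels at scale $L^{2/5}\ll T/L$.

We also cut space-time into cubes of size $T/L$. Each cube meets $\lesssim_*L^3$ tubes. By Lemma \ref{averaging}(a), $\int_Q\|u_z\|_*^2dz$ is $\lesssim_*L^{-2}$ times the squared $L^2$ norm of $u$ on the cubes near $Q$.

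\emph{The collinear part $e_Q$.} Fix a cube over $I_i$, with center $p$, and a frequency $\xi$. Consider the tubes that pass near this cube and satisfy $|\xi_\perp|\lesssim L^{-2/5}$. For these tubes, $n_Q$ is determined up to $O(L^{-2/5})$, and hence so is the direction of $p_Q$. Moreover, $\theta(p_Q)=n_Q\cdot p_Q$ differs from $n_Q\cdot p$ by $\lesssim_*T/L$, since the tube is almost orthogonal to $n_Q$. So $p_Q$ is determined up to $\lesssim_*TL^{-2/5}$. As $p_Q$ is far from $p$, the velocity $v_Q$ is determined up to $\lesssim_*L^{-2/5}$. There are thus only $\lesssim_*L^{9/5}$ such tubes. Plancherel's theorem on each cube gives
$$\sum_Q\int_Q\|(e_Q)_z\|_*^2\,dz\lesssim_*L^{-2}L^{9/5}\,T .$$
By \eqref{young} and Lemma \ref{averaging}, the $e_Q$ contribute $\lesssim_*mTL^{-1/10}$ to $\cB$.

\emph{The transverse part.} Consider the vector field
$$\partial_\sw=\sw^t\partial_s+\frac{\bar\sw\cdot(\nabla_v-t\nabla_{x_0})}{s-t}$$
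in the variables $(s,t,x_0,v)$. It fixes the point $p_t$, and it moves $p_s$ by $\sw+O(1/L)$. At any fixed time, it moves the line in the direction $\bar\sw$.

Differentiate the equation for $Y$, and the variational equation, along the fields $\bar\sw\cdot\nabla_{x_0}$ and $T^{-1}\bar\sw\cdot\nabla_v$. By \eqref{transverse} and Lemma \ref{flow}, these derivatives of $Y$ and $T\dot Y$ are $\lesssim_*1/L$. The same derivatives of $\nabla_vg$ and $T\nabla_xg$, evaluated along the trajectory, are $\lesssim_*m/L$. Using also \eqref{L1}, we see that $\partial_\sw$ applied to $Y(s)$, $Y(t)$, $V(t)$, $m^{-1}\nabla_vg$ or the cutoff of $Q$ has $BV$ norm $\lesssim_*1/L$. The smooth coefficients in $(s,t)$ are harmless, since they can be separated by Fourier series.

In particular, $(\sw\cdot\nabla_p\Phi)(s,X(s))$ equals $\partial_\sw[\Phi(s,X(s))]$, up to a multiple of $\nabla_x\Phi$ with $BV$ norm $\lesssim_*1/L$. We integrate $\partial_\sw$ by parts, and every resulting term gains a factor $1/L$. Since
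$$L^{-2}\sum_Q\int_Q\|(\Phi_{Q,\sw})_z\|_*^2\,dz\lesssim_*L^{-2}\cdot L^{-2}L^3L^{4/5}\,T=L^{-1/5}T,$$
and likewise for $\nabla_x\Phi_{Q,\sw}$, this part also contributes $\lesssim_*mTL^{-1/10}$. This proves \eqref{far}.
\end{proof}

\begin{proposition}\label{lipschitz}
Set $b'=\eta/6$. In the setting of Section \ref{sec-setting}, let $J$ be a $(T_1,\ell')$-atom and let $\psi$ be a test function.
\begin{itemize}
\item[(a)] If $e=\cut_0\cE J$, then $|\la\cN'[E]e,\psi\ra|\lx T^{-2b'}$.
\item[(b)] If $e=\cut_0(1-\cut_\ell)\cE J$ with $\Lambda^4\ell'\le\ell\le T$, then $|\la\cN'[E]e,\psi\ra|\lx T^{-a/2}(\ell'/\ell)^{3/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The core contributes $\lx T^{-a}$, by \eqref{core} and Lemma \ref{linear}(a).

Consider a piece that satisfies the hypothesis of Lemma \ref{echo}. That lemma handles the pair $(e^{osc},\psi^{osc})$. By \eqref{dev}, the terms that contain $e^r$ or $\psi^r$ are $\lx T^{2\eta-a}$.

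For any other piece, split $e$ with $\Theta_m$. Lemma \ref{nonresonant} applies to $(1-\Theta_m)e$ with $\mathsf A\lx T^{1/2}$, and gives $T^{-a}$. For $\Theta_me$, estimate \eqref{dev} and Lemma \ref{linear}(d) give
$$\max_{S\lx R\lx T}\frac{S}{(TR)^{1/2}}(1+Rm)^a\varkappa\lx\Big(\frac ST\Big)^{1/2}(1+Sm)^{2a-1/2}\lx T^{-\eta/3}.$$

(b) Put $\varrho=(\ell'/\ell)^{3/2}$. Up to negligible errors, $\wh e$ is supported in the cone $|k|\le\Lambda|\tau|/\ell$ or, for a rough atom, also in $|\tau|\ge\ell/(\Lambda T_1)\ge\Lambda^3$. In both regions, $|\xi\cdot\bv|\ge|\tau|/2$ for all $|v|\le3\Lambda$.

The cone meets each level set of $\nu$ in a cap of angular radius $\lx1/\ell$. By \eqref{bump}, the multiplier $1-\cut_\ell$ therefore gains a factor $\lx\varrho$ in the $L^2_\varsigma$ norms. For a rough atom at $\nu\ge1$, the gain is $\lx\min(1,\varrho\nu^{3/2})$. Together with \eqref{atom} and \eqref{symbol}, this gives
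\begin{equation}\label{tail}
\|e^{osc}\|_{L^2}+\|e\|_-\lx\varrho\,T^{1/2},\qquad\|\la\tau\ra^{-1}\wh{e^r}\|_{L^2}\lx\varrho .
\end{equation}
So the core contributes $\lx\varrho T^{-a}$.

For the other pieces, let $\tau_1=T^{-4a}$ and $e_1=\Gamma(\tau_1)e$. Lemma \ref{nonresonant} applies to $e-e_1$. By \eqref{tail}, we have $\mathsf A\lx\varrho(T^{1/2}+\tau_1^{-2})$, and we get $\varrho T^{-a}$. For the causal field $e_1$, we claim that
$$\|e_1\|_-\lx\varrho\,\tau_1^{1/2-a}.$$
If $T_1\ge1/\tau_1$, this follows from $\|e_1\|_-\lx\varrho T_1^{a-1/2}$. Otherwise, Sobolev's inequality gives $|\wh J|\lesssim T_1^{2+a}$ near $\xi=0$, and so $\|e_1\|_-\lx T_1^{2+a}\tau_1^{5/2}\ell^{-3/2}$. This proves the claim. Since $m\varkappa S\lesssim S^{1/2+a}$, estimate \eqref{dev} bounds the contribution of $e_1$ by $T^a\|e_1\|_-\lx\varrho T^{-a/2}$.
\end{proof}

\section{Nonlinear iteration}

Let $\cX$ be the set of sources $J$ of the form \eqref{source} that also satisfy
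\begin{equation}\label{high}
\|\chi_TP_\lambda J\|_{L^2}\le\epsilon\,T^6\lambda^{-N_1}\qquad(T,\lambda\ge1).
\end{equation}
For $J\in\cX$, the field $E=\cE(J^0+J)$ is admissible. For large $\lambda$, the symbol of $P_\lambda\cE$ is smooth and of size $1/\lambda$. Hence
\begin{equation}\label{highE}
\|\chi_RP_\lambda E\|_{L^2}\lesssim\epsilon R^6\lambda^{-N_1-1}.
\end{equation}

\begin{proposition}\label{close}
If $J\in\cX$, then $\cN[E]$ satisfies \eqref{source} and \eqref{high} with $\epsilon$ replaced by $o(\epsilon)$, uniformly in $J$. Its atoms satisfy \eqref{atom} without the factor $\la\xi\ra^{-1/2-\delta}$.
\end{proposition}

\begin{proof}
\emph{High frequencies.} By \eqref{quadratic}, it suffices to improve \eqref{high} by a factor that tends to zero as $T+\lambda\to\infty$. If $\lambda^{N_1}\le T$, then \eqref{quadratic} gives a factor $O(1/T)$.

Otherwise, take $\Lambda=\lambda^{\delta N_1}$ and $\lambda'=\lambda^{1-1/(10N_1)}$. Since $\delta N_1^2$ is small, $\lambda/\lambda'$ exceeds any fixed power of $\Lambda$. By Proposition \ref{regular}(a), $\chi_TP_\lambda\cN[P_{\le\lambda'}E]$ is negligible. It remains to estimate the forms $\cB$ and $\cB_0$, for backgrounds between $P_{\le\lambda'}E$ and $E$, when $e$ has $|k|\sim\lambda_1\ge\lambda'$ and $\psi$ has $|k|\sim\lambda$. Here we decompose $f^{in}$ only in $S$.

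Divide each set $\{R_s\sim R\}$ into $O(\lambda_1)$ intervals $I$ of length $R/\lambda_1$. On each of them, label the trajectories by a tangent line at a time in $I$, so that $\lambda_1\|Y\|_{BV(I)}\lx1$. Apply Lemma \ref{averaging}(b) to $\mathbf 1_Ie$, for which $\|\mathbf 1_Ie\|_-\lesssim\lambda_1^{-\sigma}\|\mathbf 1_Ie\|_{L^2}$, and sum over $I$. The $L^2(dz;\|\cdot\|_*)$ norm of $R_se_z$ is then $\lx S\lambda_1^\delta\|e\|_{L^2}$. In the same way, that of $\psi_z$ is $\lx\lambda^\delta\|\psi\|_{L^2}$. By \eqref{young} and \eqref{piece},
$$|\cB|+|\cB_0|\lx(\lambda\lambda_1)^\delta\|e\|_{L^2(\la p\ra\lx T)}\|\psi\|_{L^2}.$$
We take $e=P_{\lambda_1}E$ and sum over $\lambda_1$, using \eqref{highE}. This gives $\|\chi_TP_\lambda\cN[E]\|_{L^2}\lesssim\epsilon T^6\lambda^{-N_1-1/2}$.

\emph{Decomposition into atoms.} For bounded $T$, we regard $\chi_T\cN[E]$ as a rough atom. Its size is $O(\epsilon^{3/2})$, by interpolation between \eqref{quadratic} and the first step. Now let $T$ be large and $\Lambda=T^{300/N_1}$.

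Let $E^\infty$ be obtained from $E$ by dropping the atoms with $T_1>T^{400/b'}$ and applying $\cut_0$. By \eqref{highE}, Lemma \ref{linear} and \eqref{crude},
$$\|\chi_T(\cN[E]-\cN[E^\infty])\|_{L^2}\lesssim\epsilon T^{-100}.$$
For $\ell\le T$, let $E^\ell$ be obtained from $E^\infty$ by keeping only the atoms with $\Lambda^4\ell'\le\ell$ and applying $\cut_\ell$ to them. Put $J^\ell=\chi_T\cN[E^\ell]$, with $f^{in}$ cut off as in Section 4. Note that $J^1=0$.

Every field between $E^\ell$ and $E^\infty$ is a background as in Section \ref{sec-setting}. Apply Proposition \ref{lipschitz}(a) to the atoms that were dropped, and Proposition \ref{lipschitz}(b) to those that were kept. Since $T^{-a/2}\ell^{-3/2}\le T^{-a/4}\ell^{-\beta}$, duality gives
\begin{equation}\label{approx}
\Big\|w_T\Big((p/T)^\gamma\,\partial_x^{\gamma'}\big(\chi_T\cN[E]-J^\ell\big)\Big)^\wedge\Big\|_{L^2}\lx\epsilon\,T^{-2b'}\ell^{-\beta}
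\end{equation}
for $|\gamma|\le2N$ and $|\gamma'|\le6$. Here the $x$-frequencies above a fixed power of $\Lambda$ contribute $O(\epsilon T^{-50})$, by the first step and Proposition \ref{regular}(a).

Let $u=(p/T)^\gamma\partial_x^{\gamma'}(J^{2\ell}-J^\ell)$ and $M_n=\max_{|\alpha|=n}\|w_TZ^{*\alpha}\wh u\|_{L^2}$. By \eqref{approx}, $M_0\lx\epsilon T^{-2b'}\ell^{-\beta}$. By Lemma \ref{smoothing}, Proposition \ref{regular}(b) and Lemma \ref{duality}, $M_N\lx\epsilon T^C(\ell\Lambda^C)^N$. The fields $Z^*$ have bounded divergence, and $|Z^*w_T|\lesssim\Lambda w_T$ by Lemma \ref{lemD}(c). Integration by parts gives $M_n^2\lesssim M_{n-1}(M_{n+1}+\Lambda M_n)$, and hence
$$M_n\lesssim M_0^{1-n/N}M_N^{n/N}+\Lambda^nM_0\lx\epsilon\,T^{-2b'}\ell^{-\beta}(\ell\Lambda^{C})^n .$$
We used that $T^{C/N}\le\Lambda$.

Let $\ell_1\sim\ell\Lambda^C$ be dyadic, with this last exponent. As long as $\ell_1<T$, the difference $J^{2\ell}-J^\ell$ is a $(T,\ell_1)$-atom times a coefficient $\lx\epsilon T^{-2b'}\ell_1^{-\beta}$. For the first $\ell$ with $\ell_1\ge T$, estimate \eqref{approx} shows that $\chi_T\cN[E]-J^\ell$ is a rough atom times a coefficient $\lx\epsilon T^{-2b'}T^{-\beta}$. All these functions vanish for $t<0$, and their sum is $\chi_T\cN[E]$. For small $\delta$ the losses are at most $T^{b'/2}$. So we have improved \eqref{source} by a factor $O(T^{-b'/2})$, and the proof is complete.
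\end{proof}

The set $\cX$ is convex. It is also compact and metrizable for the topology of distributions, since each set of atoms is weakly compact. Suppose that $J_n\to J$ in $\cX$. Since $\cE$ gains one derivative at high frequency, $E_n\to E$ in $L^2_{loc}$. Then $\cN[E_n]\to\cN[E]$ by \eqref{crude}. For small $\epsilon$, Proposition \ref{close} and the Schauder--Tychonoff theorem give a solution $J\in\cX$ of \eqref{fixed}.

\section{Decay estimates}

We now prove Theorems \ref{main} and \ref{survival} for the solution just constructed.

\subsection{Asymptotics of the field in $L^2$}

We treat the frequencies near $\Sigma_0$; those near $-\Sigma_0$ give the complex conjugate. Extend $\tau_*$ so that $\Sigma$ is its graph, and put
$$\tau^\sharp(k)=\tau_*(k)-\frac{D}{\partial_\tau D}(\tau_*(k),k).$$
By Lemma \ref{lemD}, $\Im\tau^\sharp\ge0$, with equality exactly when $k\in\cS$. Also $|D|\sim|\tau-\tau^\sharp|\gtrsim|\tau-\tau_*|$. Taylor's formula then shows that, near $\Sigma_0$,
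$$\cE(\xi)=\frac{\mathsf r(k)}{\tau-\tau^\sharp(k)}+O(1),$$
with $\mathsf r$ bounded.

Let $J'$ be a $(T_1,\ell)$-atom. Let $J''$ be its part in the region where $\Im\tau^\sharp\le1/T_1$ and $|\tau-\tau_*|\lesssim1/T_1$, with a cutoff that is smooth in $\tau$. By \eqref{atom}, the $x$-Fourier transform of $J''$ is bounded in $L^2_kL^1_t$. The pole applied to $J''$ gives
$$i\,\mathsf r(k)\int_{-\infty}^te^{i\tau^\sharp(k)(t-s)}J''(s,k)\,ds .$$
This is bounded in $L^2_k$. By dominated convergence, it differs from $i\mathbf 1_\cS\,\mathsf r\,e^{i\tau_*t}\wh{J'}(\tau_*,k)$ by $o(1)$ as $t\to\infty$.

The rest of $\wh{\cE J'}$ is bounded in $L^2_kL^1_\tau$, by the Cauchy--Schwarz inequality and $a<\frac12$. Its contribution is therefore bounded in $L^2_x$, and it tends to zero by the Riemann--Lebesgue lemma. The only exception is the region of large $|\tau|$ for the Dirac mass in $J^0$. There $\cE$ equals $(|k|+i\tau)^{-1}$ times a bounded function of $k$, up to $O(|\xi|^{-3})$. This term is bounded, and it is $O(1/t)$ by an integration by parts in $\tau$.

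Summing over the atoms, we obtain $\|E(t)\|_{L^2}\lesssim\epsilon$ and the first claim of Theorem \ref{survival}, with
$$\cA(k)=i\,\mathsf r(k)\,(\wh{J^0}+\wh J)(\tau_*(k),k).$$
The contribution of $J$ is $o(\epsilon)$, by Proposition \ref{close}. That of $J^0$ is the explicit term in \eqref{amplitude}, because $J^0$ has zero divergence. In $\|E(t)\|_{L^2}^2$, the cross term between the wave and its conjugate has the strictly convex phase $\tau_*(k)+\tau_*(-k)$, so it tends to zero. This proves Theorem \ref{survival}.

The same argument applies to $\partial_x^{\gamma'}E$ for $|\gamma'|\le6$. So $E$ is bounded and continuous on $t\ge0$ with values in $H^6$, and the solution is classical. Uniqueness follows from a weighted $L^2$ estimate for the difference of two solutions, using \eqref{gradf} and the continuity equation to control $\partial_tE$.

\subsection{Bounds on $E$}

Let $t\ge1$, and let $p$ lie in the annulus $R$, so that $R\gtrsim t$. We apply Lemma \ref{linear}(b) with $\tau_0=R^{10}$. The part of $E$ and of $\rho=\nabla\cdot E$ with $|\tau|\lesssim\tau_0$ is $O(\epsilon R^{-3/2+C\delta})$ at $p$. The remaining part is $O(\epsilon\tau_0^{-1/2})$ in $H^2_x$, by the $L^2_kL^1_\tau$ bound above, or by integration by parts for the Dirac mass. Taking $C\delta\le\delta_0$ gives \eqref{decay}.

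\subsection{Scattering}

Let $h(t,x,v)=f(t,x+tv,v)$, and let $t\le t'\le2t$ with $t$ large. If $|v|\ge t^{1/4}$, then $|h-\mu|\lesssim\epsilon t^{-1}$ at both times. Otherwise, follow the characteristic through $(t',x+t'v,v)$ back to time $t$.

Suppose first that it meets no resonant block. By the proof of Lemma \ref{flow}, it arrives within $O(\epsilon t^{-b/3})$ of $x+tv$, with a velocity within $O(\epsilon t^{-1-b/3})$ of $v$. By \eqref{gradf}, $|h(t')-h(t)|\lesssim\epsilon t^{-b/4}$.

If it meets a resonant block, then $|x|\gtrsim t$ by Lemma \ref{tangency}. The trajectories that determine $h(t)$ and $h(t')$ then stay in $\la p\ra\gtrsim t^{3/4}$, and they start at distance $\gtrsim t$ from the origin. Hence $|h-\mu|\lesssim\epsilon t^{-1/2}$ at both times.

In all cases $\|h(t')-h(t)\|_{L^\infty}\lesssim\epsilon t^{-b/4}$. Summing over dyadic times gives \eqref{scatter} with $c=b/4$. This completes the proof of Theorem \ref{main}.

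\end{document}
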